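\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Space-filling ancient solutions]{Space-filling ancient solutions to curve shortening and mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a conjecture of Huisken: there are closed embedded ancient solutions to curve shortening flow which fill out the round two-sphere as $t\to-\infty$. In fact, in the sphere, the plane and the hyperbolic plane, the timeslices of such space-filling solutions are dense in an explicit open set of curves, and their lengths can grow faster than any prescribed function. In particular, every smooth closed convex plane curve is a smooth limit of timeslices of closed embedded ancient solutions. By a different method, we construct a space-filling eternal mean curvature flow of embedded hyperspheres in the round sphere of every dimension, and one of embedded free boundary discs in the unit three-ball. Half of the latter is a space-filling solution to the mixed Dirichlet--Neumann problem.
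\end{abstract}

\maketitle

\section{Introduction}

One expects the ancient trajectories of a gradient flow to be scarce, and to be organized by the critical points of the functional. In a compact ambient space, for instance, an embedded ancient curve shortening flow ``should'' emerge from a geodesic along one of its finitely many unstable directions.

This expectation has been confirmed many times, always under an additional hypothesis. Convex ancient solutions have been classified in the plane \cite{BLT,DHS}, in the sphere \cite{BryanLouie}, in convex domains with free boundary \cite{BBC,BL} and, by Langford, Liu and McNamara \cite{LLM}, in the disc with mixed Dirichlet--Neumann boundary condition. Convexity can sometimes be traded for a bound on size. Choi and Mantoulidis \cite{CM} proved that the only closed embedded ancient solutions of bounded length in $S^2$ are the great circles and the shrinking circles (see \cite{GL} for certain warped products), and Choi, Seo, Su and Zhao \cite{CSSZ} proved that the only closed embedded ancient solutions of finite entropy in $\R^2$ are the shrinking circles and the Angenent ovals.

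Much less is known when no such hypothesis is made. In the plane, there are closed embedded examples modelled on the Yin-Yang spiral \cite{Charyyev,ZOKA}. In the sphere, Huisken conjectured that there are ancient solutions which fill out $S^2$ as $t\to-\infty$; the conjecture is recorded after Corollary 1.3 in \cite{CM}. Bourni and Franz \cite{BF} have posed the problem of constructing ancient solutions which fill up the ambient manifold in the free boundary setting.

Let us say that an ancient solution $\{\Gamma_t\}$ \emph{fills} the ambient space if
\[
\dist(x,\Gamma_t)\to0\;\;\text{as}\;\;t\to-\infty\;\;\text{for every point}\;\;x\,.
\]
Our main result proves Huisken's conjecture, and shows that such solutions are abundant. Let $M$ be $S^2$, $\R^2$ or $H^2$, and fix $o\in M$. The \emph{poles} are $o$ and, when $M=S^2$, its antipode. We call a smooth closed embedded curve \emph{admissible} if it bounds a closed disc containing no pole, and the distance from $o$ has exactly two critical points along it, both nondegenerate. This is an open condition.

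\begin{thm}\label{thm:main}
Let $\Gamma\subset M$ be an admissible curve, $\cU$ a neighbourhood of $\Gamma$ in the smooth topology, and $\Phi:(-\infty,0]\to\R$ a continuous function. There exists an ancient curve shortening flow $\{\Gamma_t\}_{t\in(-\infty,0]}$ of smooth closed embedded curves in $M$ such that
\begin{itemize}
\item $\Gamma_0\in\cU$,
\item $\{\Gamma_t\}$ fills $M$, and
\item $\length(\Gamma_t)\ge\Phi(t)$ for all $t\le-1$.
\end{itemize}
\end{thm}

A closed convex plane curve of positive curvature is admissible when $o$ is far enough away. So \emph{every smooth closed convex plane curve is a smooth limit of timeslices of closed embedded ancient solutions}. The same is true of every smooth curve in $S^2$ which is sufficiently $C^2$-close to a great circle. (Perturb it so that it contains a point $p$ but not $-p$, and take $o$ near $p$, on the same side of the curve as $-p$.) Thus the rigidity found in \cite{CM,CSSZ} disappears entirely with the bound on size: any closed condition which holds on the timeslices of all closed embedded ancient solutions must hold on all admissible curves.

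Space-filling also occurs in higher dimensions, and in the presence of a boundary.

\begin{thm}\label{thm:higher}
For every $n\ge1$, there exists a mean curvature flow $\{M_t\}_{t\in\R}$ of smoothly embedded $n$-spheres in $S^{n+1}$ which fills $S^{n+1}$ and converges smoothly to an equator as $t\to+\infty$.

There also exists a free boundary mean curvature flow $\{M_t\}_{t\in\R}$ of smoothly embedded discs in the unit ball $B^3$ which fills $B^3$ and converges smoothly to an equatorial disc as $t\to+\infty$. It is the odd doubling of a flow of half-discs, also filling $B^3$, with Dirichlet condition on a diameter and Neumann condition on $\partial B^3$.

In each case, $\area(M_t)\to\infty$ as $t\to-\infty$.
\end{thm}

The flow in the ball provides an example of the kind sought in \cite{BF} (although not a mean convex one). The flow of half-discs solves the three-dimensional version of the boundary value problem of \cite{LLM}, with the Dirichlet condition placed at the centre.

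To prove Theorem \ref{thm:main}, we solve the flow \emph{backwards}, approximately, for a definite time $T$. We add a suitable amount of area to each end of the disc bounded by $\Gamma$, and then rotate each circle about $o$ through a large, rapidly oscillating angle. This preserves embeddedness and creates many nested fingers, whose areas are chosen so that they all finish retracting after time $T$. At that moment, the curve $\Gamma$ reappears. The ancient solution is obtained by iterating this step, as in the abstract Mittag-Leffler theorem on inverse limits. The fingers resemble the ancient trombones of Angenent and You \cite{AY}. The principle that area determines a delay before regularity sets in, and its study by means of the primitive of a graph function, are due to Sobnack and Topping \cite{ST} (see also \cite{Sobnack}). The solutions of Theorem \ref{thm:higher} are instead limits of very old solutions trapped between barriers, as in \cite{BL,LLM}; here the barriers spiral around an unstable minimal hypersurface.

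\section{Preliminaries}

Denote by $K\in\{1,0,-1\}$ the curvature of $M$, and write its metric in polar coordinates about $o$ as $dr^2+\rho^2d\theta^2$, where $\rho$ is $\sin r$, $r$ or $\sinh r$. The functions
\[
a:=\int_0^r\rho\,dr\,,\;\;x_1:=\rho\cos\theta\;\;\text{and}\;\;x_2:=\rho\sin\theta
\]
are smooth on $M$, with $\nabla^2a=(1-Ka)\langle\cdot,\cdot\rangle$ and $\nabla^2x_i=-Kx_i\langle\cdot,\cdot\rangle$. Set
\[
\tau(t):=\int_0^t\e^{-Kt'}dt'\;\;\text{and}\;\;c:=\e^{-Kt}a+\tau\,.
\]
Then $c$, $\e^{-Kt}x_1$ and $\e^{-Kt}x_2$ solve the heat equation $(\partial_t-\partial_s^2)u=0$ along every curve shortening flow, where $s$ denotes arclength. The level sets of $c$ are the circles about $o$, moving by curve shortening flow. We will usually label timeslices by $\tau$ rather than $t$, and we measure a set $E$ at time $t$ by its weighted area
\[
|E|:=\e^{-Kt}\area(E)=\int_Ed\theta\,dc\,.
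\]
The caps $\{c<z\}$ and $\{c>z\}$ have weighted areas
\[
V^-(z,\tau)=2\pi(z-\tau)\;\;\text{and}\;\;V^+(z,\tau)=\begin{cases}2\pi(2-z-\tau)&\text{if }K=1,\\ \infty&\text{if }K\le0.\end{cases}
\]

We shall use two classical results. By Grayson's theorem \cite{Grayson}, a closed embedded curve in $M$ remains smooth and embedded under the flow, either forever or until it shrinks to a point. By the Sturmian theorem \cite{Angenent}, the number of zeroes of a nontrivial solution to the heat equation along a closed flow is nonincreasing, is finite after the initial time, and drops strictly across any time at which there is a multiple zero.

Consider a flow $\{\Gamma_\tau\}$ which starts from an admissible curve. Let $D_\tau$ be the continuously varying closed disc bounded by $\Gamma_\tau$ which initially contains no pole. Denote by $z_-(\tau)$ and $z_+(\tau)$ the least and greatest values of $c$ on $\Gamma_\tau$, and set
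\[
A^-(z,\tau):=|D_\tau\cap\{c<z\}|\;\;\text{and}\;\;A^+(z,\tau):=|D_\tau\cap\{c>z\}|\,.
\]
These functions are continuous, and $2\pi$-Lipschitz in $z$. By the maximum principle, the interval $(z_-(\tau),z_+(\tau))$ shrinks as $\tau$ increases.

\begin{lem}\label{lem:structure}
For $z_-(\tau)<z<z_+(\tau)$, the set $D_\tau\cap\{c=z\}$ is a single arc, $g_1(z,\tau)\le\theta\le g_2(z,\tau)$. The functions $g_i$ are smooth and satisfy
\begin{equation}\label{eq:graph}
\partial_\tau g_i=\partial_z\psi_i\,,\;\;\text{where}\;\;\psi_i:=\arctan(w\,\partial_zg_i)\;\;\text{and}\;\;w(z,\tau):=\e^{-Kt}\rho^2>0\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:areas}
\partial_zA^\pm=\pm(g_1-g_2)\,,\;\;\partial_\tau A^\pm=-\pi\pm(\psi_1-\psi_2)\;\;\text{and}\;\;\tfrac{d}{d\tau}|D_\tau|=-2\pi\,.
\end{equation}
\end{lem}
\begin{proof}
The function $c-z$ has at most two zeroes on the initial curve, and at least two for as long as $z_-(\tau)<z<z_+(\tau)$. By the Sturmian theorem, it has exactly two during this time, both simple. This yields the functions $g_i$.

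A graph $\theta=f(a,t)$ makes the angle $\psi=\arctan(\rho^2f_a)$ with the radial direction, and its curvature satisfies $\kappa\,ds=d\psi+(1-Ka)\,d\theta$. Since the area element is $da\,d\theta$, the graph moves by curve shortening flow precisely when $f_t=\psi_a+(1-Ka)f_a$. The substitution $a=\e^{Kt}(z-\tau)$ turns this into \eqref{eq:graph}.

The arc $D_\tau\cap\{c=z\}$ cuts $D_\tau$ into two discs, each bounded by two arcs which move by curve shortening flow. By the Gauss--Bonnet formula, the $t$-derivative of the area of either disc is $K$ times its area minus the sum of its two interior angles. These angles are $\frac\pi2\mp\psi_1$ and $\frac\pi2\pm\psi_2$, and \eqref{eq:areas} follows. (It does not matter here whether $D_\tau$ contains a pole.)
\end{proof}

Given a primitive of $g_i$ at one time, integrating $\psi_i$ in $\tau$ yields a primitive $P$ of $g_i$ at later times which satisfies
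\begin{equation}\label{eq:potential}
P_\tau=\arctan(wP_{zz})\,.
\end{equation}
In particular, $|P_\tau|<\frac\pi2$. The next lemma shows that rapid oscillations of $P$ decay at almost exactly this maximal speed. In this lemma and the one after it, $I$ is a compact interval, $G\in C^\infty(I)$, and $w\ge w_0$ for some constant $w_0>0$. No boundary condition is imposed.

\begin{lem}[Decay of oscillations]\label{lem:decay}
Let $\sigma>0$, and let $P$ solve \eqref{eq:potential} on $I\times[-\sigma,\tau_1]$ with
\[
P(z,-\sigma)=G(z)+\tfrac{\pi\sigma}{2}\cos(Nz)\,.
\]
There is a constant $C=C(\sigma,w_0,G)$ such that
\begin{equation}\label{eq:decay upper}
|P(z,\tau)-G(z)|\le\tfrac\pi2|\tau|+\tfrac CN\;\;\text{whenever}\;\;\dist(z,\partial I)\ge\tfrac{2\pi}N\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:decay lower}
P(z,\tau)-G(z)\ge\tfrac\pi2|\tau|\;\;\text{whenever}\;\;\cos(Nz)=1\;\;\text{and}\;\;\tau\le0\,.
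\end{equation}
\end{lem}
\begin{proof}
Inequality \eqref{eq:decay lower} is immediate from $|P_\tau|<\frac\pi2$. For the same reason, it suffices to prove \eqref{eq:decay upper} for $\tau\le0$.

Let $J=[p-\frac\pi N,p+\frac\pi N]\subset I$, where $\cos(Np)=1$. On $\partial J$, the speed bound gives $P\le G+\frac\pi2\tau\le G$. Set $\eta:=\pi/(N\sqrt{w_0})$ and
\[
B(z,\tau):=\max_JG-\tfrac\pi2\tau+\eta\left(1+\tau+\sigma-\tfrac{N^2}{\pi^2}(z-p)^2\right).
\]
Then $B\ge P$ on $\partial J$ and at time $-\sigma$, while
\[
\arctan(wB_{zz})\le-\frac\pi2+\frac{\pi^2}{2w_0\eta N^2}=-\frac\pi2+\frac\eta2<B_\tau\,.
\]
So $P\le B\le G+\frac\pi2|\tau|+\frac CN$ on $J$ by the maximum principle. Every point at distance at least $\frac{2\pi}N$ from $\partial I$ lies in such an interval $J$. The lower bound is obtained in the same way, from the intervals centred at points where $\cos(Np)=-1$.
\end{proof}

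Uniform control on $P$ turns into uniform control on $P_z$ after a short delay. We prove this by doubling variables (cf.\ \cite{AC}).

\begin{lem}\label{lem:smoothing}
Let $P$ solve \eqref{eq:potential} on $I\times[0,\tau_1]$, and set $\omega:=\arctan(2w_0)$. If $|P(\cdot,0)-G|\le\frac13\omega\tau_1$ on $I$, then
\[
|P_z(z,\tau_1)-G'(z)|\le C(G)\sqrt{\tau_1}\;\;\text{whenever}\;\;\dist(z,\partial I)\ge3\sqrt{\tau_1}\,.
\]
\end{lem}
\begin{proof}
Fix such a point $z$, set $\ell:=3\sqrt{\tau_1}$ and $L:=\max_{[z-\ell,z+\ell]}G'+4\ell$, and consider
\[
Z:=P(y,\tau)-P(x,\tau)-L(y-x)+2(y-x)^2-(x-z)^2-(y-z)^2-\omega(\tau_1-\tau)
\]
for $z-\ell\le x\le y\le z+\ell$ and $0\le\tau\le\tau_1$. The choice of $L$ ensures that
\[
G(y)-G(x)-L(y-x)+2(y-x)^2\le0\,.
\]
Hence $Z<0$ when $\tau=0$. Since $2|P-G|\le\frac{4\pi}3\tau_1<\ell^2$ throughout, $Z<0$ also when $x=z-\ell$ or $y=z+\ell$. Clearly $Z\le0$ when $x=y$. At a positive maximum of $Z$ we would therefore have $P_{zz}(y,\tau)\le-2$, $P_{zz}(x,\tau)\ge2$ and $0\le Z_\tau\le-2\omega+\omega$, which is impossible. So $Z\le0$. Taking $\tau=\tau_1$, $x=z$ and $y\searrow z$ gives $P_z(z,\tau_1)\le L$. The same argument applies to $-P$.
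\end{proof}

\section{Existence}

Fix an admissible curve $\Gamma$ and a number $T\in(0,1]$, and set $\sigma:=-\tau(-T)>0$. We regard $\Gamma$ as a curve at time zero, and write the disc which it bounds as
\[
D=\{\bar z_-\le c\le\bar z_+\,,\;\bar g_1(c)\le\theta\le\bar g_2(c)\}\,.
\]
Denote its area functions by $\bar A^\pm(z)$. We first find flows which start at time $-T$ and come close to $\Gamma$, in a weak sense, just after time zero.

\begin{lem}[Old solutions with a prescribed future]\label{lem:old}
There exist curve shortening flows $\{\Gamma^j_\tau=\partial D^j_\tau\}$, starting from admissible curves at $\tau=-\sigma$, and times $\tau_j\searrow0$, with the following properties.
\begin{enumerate}
\item[(a)] $\dist(x,\Gamma^j_{-\sigma})\to0$ for every $x\in M$, and $\length(\Gamma^j_{-\sigma})\to\infty$.
\item[(b)] $|D^j_\tau|=|D|-2\pi\tau$.
\item[(c)] For each compact interval $I\subset(\bar z_-,\bar z_+)$ there is some $\tau_I>0$ such that $I\subset(z^j_-(\tau),z^j_+(\tau))$ for all $\tau\le\tau_I$ and all large $j$.
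\item[(d)] $g^j_i(\cdot,\tau_j)\to\bar g_i$ locally uniformly in $(\bar z_-,\bar z_+)$ for $i=1,2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I_j$ be an increasing sequence of compact intervals which exhausts $(\bar z_-,\bar z_+)$. In the coordinates $(\theta,c)$ at time $-\sigma$, choose a disc $\tilde D^j$, with admissible boundary and containing no pole, such that
\begin{itemize}
\item over $I_j$, it is given by $\bar g_1\le\theta\le\bar g_2$;
\item its parts above and below $I_j$ each have weighted area $\pi\sigma$ greater than the corresponding part of $D$;
\item as $j\to\infty$, the range of $c$ on $\tilde D^j$ exhausts the range of $c$ on the complement of the poles.
\end{itemize}
This is possible because the angular width of $\tilde D^j$ away from $I_j$ may be chosen freely in $(0,2\pi)$, and $\bar A^\pm(z)+\pi\sigma<V^\pm(z,0)+2\pi\sigma=V^\pm(z,-\sigma)$.

Let $D^j_{-\sigma}$ be the image of $\tilde D^j$ under the shear
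\[
(\theta,c)\mapsto\left(\theta-\tfrac{\pi\sigma}2N_j\sin(N_jc),\,c\right).
\]
This diffeomorphism preserves $c$ and area, so $\Gamma^j_{-\sigma}:=\partial D^j_{-\sigma}$ is admissible. We choose $N_j\nearrow\infty$ so quickly that $\Gamma^j_{-\sigma}$ attains every angle $\theta$ over each interval of length $2\pi/N_j$ in its range of $c$. Then (a) holds. Property (b) follows from \eqref{eq:areas}. In particular, by Grayson's theorem, each of the flows exists for as long as the flow of $\Gamma$ does.

Now fix $I$. Let $m>0$ be the least value taken on $I$ by the four functions $\bar A^\pm$ and $V^\pm(\cdot,0)-\bar A^\pm$, and set $\tau_I:=\frac m{4\pi}$. The flows exist beyond time $\tau_I$, and $w$ has a positive lower bound on $I\times[-\sigma,\tau_I]$. Take $j$ so large that $I\subset I_j$, and let $G_i$ be a primitive of $\bar g_i$. For as long as $I\subset(z^j_-(\tau),z^j_+(\tau))$, the function $g^j_i$ has a primitive $P_i$ on $I$ which solves \eqref{eq:potential} with initial value $G_i+\frac{\pi\sigma}2\cos(N_jz)$. Integrating \eqref{eq:areas}, we find that
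\[
A^\pm(z,\tau)=\bar A^\pm(z)-\pi\tau\pm E(z,\tau)\,,\;\;\text{where}\;\;E:=(P_1-G_1)-(P_2-G_2)\,.
\]
Let $p\in I$ satisfy $\cos(N_jp)=1$ and $\dist(p,\partial I)\ge2\pi/N_j$. By \eqref{eq:decay upper} and \eqref{eq:decay lower},
\[
|E(p,\tau)|\le\pi\max\{\tau,0\}+C/N_j\,.
\]
So, for large $j$ and $\tau\le\tau_I$,
\begin{equation}\label{eq:four areas}
A^\pm(p,\tau)\ge\tfrac m4\;\;\text{and}\;\;V^\pm(p,\tau)-A^\pm(p,\tau)\ge\tfrac m4\,.
\end{equation}
Suppose that the inclusion in (c) first fails at a time $\tau_\ast\le\tau_I$, say with $z^j_+(\tau_\ast)=\max I$. By continuity, \eqref{eq:four areas} still holds at $\tau_\ast$. But the cap $\{c>\max I\}$ is then either contained in or disjoint from $D^j_{\tau_\ast}$. Choosing $p$ within $4\pi/N_j$ of $\max I$, we find that one of $A^+(p,\tau_\ast)$ and $V^+(p,\tau_\ast)-A^+(p,\tau_\ast)$ is at most $8\pi^2/N_j$, which is impossible for large $j$. The lower endpoint is treated in the same way. This proves (c).

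Finally, \eqref{eq:decay upper} gives $|P_i(\cdot,0)-G_i|\le C/N_j$ on any compact subinterval of the interior of $I$, for large $j$. So (d) follows from Lemma \ref{lem:smoothing}, with $\tau_j:=N_j^{-1/2}$.
\end{proof}

\subsection{Smooth convergence}

By (b) and (d), the symmetric difference of $D^j_{\tau_j}$ and $D$ has area tending to zero. In particular,
\begin{equation}\label{eq:area convergence}
A^\pm(\cdot,\tau_j)\to\bar A^\pm\;\;\text{uniformly as}\;\;j\to\infty\,.
\end{equation}
However, $D^j_{\tau_j}$ could still carry long, thin, tightly wound tails at its two ends. We now show that these disappear immediately.

\begin{lem}\label{lem:tips}
For each sufficiently small $\tau'>0$ there exists $\eps>0$ such that
\[
\bar z_-+\eps\le z^j_-(\tau')\;\;\text{and}\;\;z^j_+(\tau')\le\bar z_+-\eps\;\;\text{for all large}\;\;j\,.
\]
\end{lem}
\begin{proof}
We prove the second inequality; the first is obtained in the same way from $A^-$. Fix $z_0\in(\bar z_-,\bar z_+)$. Using (c), choose $\eps_0,\tau_0>0$ so small that the interval $J:=[\bar z_+-\eps_0,\bar z_++\eps_0]$ lies above $z_0$, that $V^+>6\pi\eps_0$ on $J\times[0,\tau_0]$, and that $z^j_-(\tau_0)<z_0$ for large $j$. Let $w_1$ be the maximum of $w$ on $J\times[0,\tau_0]$. Given $\tau'\in(0,\tau_0)$ and a large number $\Lambda$, set
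\[
\gamma:=\pi-2\arctan(w_1\Lambda)\,,\;\;v:=\frac\gamma{8\Lambda\eps_0}\;\;\text{and}\;\;B(z,\tau):=\Lambda(z-\bar z_++v\tau)^2+\frac\gamma2(\tau'-\tau)\,.
\]
Note that $\gamma$ is comparable to $\Lambda^{-1}$, and that $B_\tau\ge-\frac34\gamma$ on $J\times[0,\tau']$. Since the maximum of $c$ on $\Gamma$ is nondegenerate,
\[
\bar A^+(z)\le C|z-\bar z_+|^{3/2}\le\Lambda(z-\bar z_+)^2+C'\Lambda^{-3}\;\;\text{on}\;\;J\,.
\]
We may therefore fix $\Lambda$ so large that $\bar A^+<B(\cdot,0)$ on $J$, and also
\[
v\tau'<\tfrac{\eps_0}2\,,\;\;\tfrac\gamma2\tau'<2\pi\eps_0\;\;\text{and}\;\;\tfrac14\Lambda\eps_0^2>|D|\,.
\]
By (b) and \eqref{eq:area convergence}, for large $j$ we have $A^+<B$ on the parabolic boundary of $J\times[\tau_j,\tau']$.

Suppose that $A^+$ first touches $B$ at $(z,\tau)$, with $\tau<\tau'$. Then
\[
0<A^+(z,\tau)\le A^+(\bar z_+-v\tau,\tau)+4\pi\eps_0\le\tfrac\gamma2\tau'+4\pi\eps_0<V^+(z,\tau)\,.
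\]
So $\Gamma^j_\tau$ enters the cap $\{c>z\}$. Thus $z^j_-(\tau)<z<z^j_+(\tau)$, and \eqref{eq:areas} applies. At the point of contact, $\partial_z(g_1^j-g_2^j)=A^+_{zz}\le2\Lambda$. Since $\arctan x-\arctan y\le2\arctan\frac\ell2$ whenever $x-y\le\ell$ and $\ell\ge0$, we obtain
\[
-\tfrac34\gamma\le B_\tau\le A^+_\tau=-\pi+\psi_1-\psi_2\le-\gamma\,,
\]
a contradiction. Hence $A^+\le B$ up to time $\tau'$, and in particular $A^+(\bar z_+-v\tau',\tau')=0$. The claim follows with $\eps=v\tau'$.
\end{proof}

We now compare the flows with circles whose centres differ slightly from $o$. By Lemma \ref{lem:tips}, those circles which meet $\Gamma^j_{\tau'}$ did not meet the tails at earlier times.

\begin{lem}\label{lem:length}
For each sufficiently small $\tau'>0$, the length of $\Gamma^j_{\tau'}$ is bounded independently of $j$.
\end{lem}
\begin{proof}
With $\eps$ as in Lemma \ref{lem:tips}, set $J_k:=[\bar z_-+\frac k4\eps,\bar z_+-\frac k4\eps]$ for $k=1,\dots,4$. Let $\zeta(z)$ be a cutoff function which is supported in $J_1$ and equal to one on $J_2$. By (c), for large $j$ the functions $g=g^j_i$ are defined on $J_1\times[\tau_j,\tau'']$, where $\tau'':=\min\{\tau',\tau_{J_1}\}$. By \eqref{eq:graph} and the bound $|\psi|<\frac\pi2$,
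\[
\frac d{d\tau}\int\zeta^2g^2\,dz+2\int\zeta^2g_z\psi\,dz=-4\int\zeta\zeta'g\psi\,dz\le\int\zeta^2g^2\,dz+\pi^2\int(\zeta')^2\,dz\,.
\]
The integral $\int\zeta^2g^2\,dz$ is bounded at time $\tau_j$ by (d). Moreover, $g_z\psi\ge0$ and $g_z\psi\ge\arctan(w_0)(|g_z|-1)$, where $w_0>0$ is a lower bound for $w$ on $J_1\times[0,\tau'']$. So $\int_{\tau_j}^{\tau''}\int_{J_2}|g_z|\,dz\,d\tau\le C$, and there are times $\hat\tau_j\in[\tau_j,\tau']$ such that
\begin{equation}\label{eq:local length}
\length\big(\Gamma^j_{\hat\tau_j}\cap\{c\in J_2\}\big)\le C\,.
\end{equation}

Consider $u:=c+\eta\,\e^{-Kt}x_i$, which solves the heat equation along the flow. Since $|x_i|\le1+a$, we may fix $\eta>0$ so small that, everywhere in $M$ and for all $\tau\in[0,\tau']$,
\[
c\in J_4\implies u\in J_3\implies c\in J_2\,.
\]
By Lemma \ref{lem:tips}, $u$ takes values in $J_3$ on $\Gamma^j_{\tau'}$. So the coarea formula, the Sturmian theorem and \eqref{eq:local length} yield
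\[
\int_{\Gamma^j_{\tau'}}|u_s|\,ds=\int_{J_3}\#\big(\Gamma^j_{\tau'}\cap\{u=y\}\big)\,dy\le\int_{J_3}\#\big(\Gamma^j_{\hat\tau_j}\cap\{u=y\}\big)\,dy\le C\,.
\]
The total variation of $c$ along $\Gamma^j_{\tau'}$ is at most $2(\bar z_+-\bar z_-)$. Thus $a$, $x_1$ and $x_2$ all have bounded total variation along $\Gamma^j_{\tau'}$, and the claim follows since $ds\le|da|+|dx_1|+|dx_2|$.
\end{proof}

We now return to the original time variable. Let $\{\bar\Gamma_t=\partial\bar D_t\}_{t\ge0}$ be the flow starting from $\Gamma=\partial D$.

\begin{prop}\label{prop:smooth}
There are arbitrarily small times $t>0$ at which a subsequence of the curves $\Gamma^j_t$ converges smoothly to $\bar\Gamma_t$.
\end{prop}
\begin{proof}
Fix a small $t'>0$. For $t\in[t',4t']$ and large $j$, the curves $\Gamma^j_t$ lie in a fixed compact set by Lemma \ref{lem:tips}. Their lengths are bounded above by Lemma \ref{lem:length}, and below by (b). Since length decreases at the rate $\int\kappa^2ds$, this integral is bounded, independently of $j$, at some time in $[t',2t']$. The equation $\kappa_t=\kappa_{ss}+\kappa^3+K\kappa$ and interpolation give the standard inequality
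\[
\frac d{dt}\int\kappa^2\,ds\le-\int\kappa_s^2\,ds+C\left(1+\int\kappa^2\,ds\right)^3,
\]
so $\int(\kappa^2+\kappa_s^2)\,ds$, and hence $\max|\kappa|$, is bounded at some time in $[t',3t']$. By the maximum principle and the usual derivative estimates, a subsequence of the flows then converges smoothly, on some open subinterval of $(t',4t')$, to a flow $\{\Gamma'_t\}$ of immersed closed curves.

This flow is embedded. Indeed, two local sheets of it which meet are limits of disjoint sheets, so they are tangent and ordered, and hence coincide locally by the strong maximum principle. Thus $\Gamma'_t$ is a cover of an embedded curve. The degree is one, because the nearby curves $\Gamma^j_t$ are connected and embedded. So $D^j_t$ converges to a disc $D'_t$ bounded by $\Gamma'_t$.

Let $D^\ast$ be a smooth closed disc in the interior of $D$. By (d), it lies in $D^j_{\tau_j}$ for large $j$. The avoidance principle then shows that $D'_t$ contains the time $t$ evolution of $D^\ast$. Letting $D^\ast$ converge smoothly to $D$, we find that $\bar D_t\subset D'_t$. But these two discs have the same area by (b), so they coincide.
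\end{proof}

\subsection{The ancient solution}

Equip $C^\infty(S^1,M)$ with a complete metric which induces the smooth topology, and let $\cX$ be the open subset consisting of embeddings with admissible image. Denote by $S_t$ the time $t$ map of curve shortening flow (with normal velocity). It is defined and continuous on an open set of embeddings, and commutes with reparametrization.

Since $S_t\gamma\to\gamma$ as $t\to0$, Lemma \ref{lem:old} and Proposition \ref{prop:smooth} have the following consequence.

\begin{prop}\label{prop:step}
Given a nonempty open set $\cU\subset\cX$ and $T\in(0,1]$, there exist $T'\in(T,2T)$ and a sequence $\gamma_j\in\cX$ such that $S_{T'}\gamma_j\in\cU$, $\length(\gamma_j)\to\infty$, and $\dist(\cdot,\gamma_j(S^1))\to0$ locally uniformly in $M$.\qed
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cU_0\subset\cX$ be a nonempty open set of parametrizations of curves in $\cU$. Using Proposition \ref{prop:step} and the continuity of the flow, we inductively choose numbers $T_k\in(\frac1{2k},\frac1k)$ and nonempty open sets $\cU_k$ with the following properties, where $t_0:=0$ and $t_k:=-(T_1+\dots+T_k)$.
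\begin{itemize}
\item $\overline{\cU_k}\subset\cX$, the map $S_{T_k}$ is defined on $\overline{\cU_k}$, and $S_{T_k}(\overline{\cU_k})\subset\cU_{k-1}$.
\item $S_{t_i-t_k}(\cU_k)$ has diameter less than $\frac1k$ for $0\le i\le k$.
\item Each curve in $\cU_k$ passes within $\frac1k$ of every point of $B_k(o)$, and has length greater than $\max_{[-k-1,0]}\Phi$.
\end{itemize}
For fixed $i$, the closures of the sets $S_{t_i-t_k}(\cU_k)$, $k\ge i$, are nested. By completeness, they intersect in a single point $\gamma_i\in\overline{\cU_i}$. By continuity, $S_{T_{i+1}}\gamma_{i+1}=\gamma_i$, and in particular $\gamma_i\in\cU_i$. The flows which start from $\gamma_k$ at time $t_k$ therefore extend one another. Since $t_k\to-\infty$, they define a smooth embedded ancient solution $\{\Gamma_t\}_{t\le0}$ with $\Gamma_0\in\cU$.

Each $t\le-1$ lies in an interval $[t_{k+1},t_k]\subset[-k-1,0]$ with $k\ge1$, and then
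\[
\length(\Gamma_t)\ge\length(\Gamma_{t_k})>\Phi(t)\,.
\]
Finally, fix $x\in M$ and a small $r>0$. Suppose that $\Gamma_t$ misses $B_r(x)$ for some $t\in[t_{k+1},t_k]$. If $k$ is large, then $T_{k+1}$ is small, and comparison with a shrinking circle shows that $\Gamma_{t_k}$ misses $B_{r/2}(x)$. This is impossible for large $k$. So the solution fills $M$.
\end{proof}

\section{Higher dimensions}

We turn to Theorem \ref{thm:higher}; the notation of the previous sections is no longer needed. Let $X$ be the sphere $S^{n+1}\subset\C\times\R^n$ or the closed ball $B^3\subset\C\times\R$. We write its points as $(\rho\e^{i\theta},y)$ and call $\{\rho=0\}$ the \emph{axis}. A function on $X$ is \emph{symmetric} if it factors through the following convex set $\Omega$.
\begin{itemize}
\item For $S^2$, $\Omega$ is the interval $0\le r\le\pi$, where $(\rho,y)=(\sin r,\cos r)$.
\item For $S^{n+1}$ with $n\ge2$, $\Omega$ is the interval $0\le r\le\frac\pi2$, where $\rho=\sin r$.
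\item For $B^3$, $\Omega$ is the half-disc $\{(\rho,y):\rho\ge0,\ \rho^2+y^2\le1\}$.
\end{itemize}
If $f$ is smooth and symmetric, then $(\xi,y)\mapsto(\e^{if}\xi,y)$ is a diffeomorphism of $X$. It takes $\{\operatorname{Im}\xi=0\}$ to a smoothly embedded sphere or disc $M[f]$, which is the odd doubling across the axis of the graph $\{\theta=f\}$. Since $\Delta\theta=0$ and $|\nabla(f-\theta)|^2=|\nabla f|^2+\rho^{-2}$, the level set equation for $f-\theta$ shows that $M[f(\cdot,t)]$ moves by mean curvature flow, meeting $\partial X$ orthogonally, precisely when
\begin{equation}\label{eq:twist}
\left\{\begin{aligned}
f_t={}&\Delta f-\frac{\rho^2\nabla^2f(\nabla f,\nabla f)-\rho^{-1}\langle\nabla\rho,\nabla f\rangle}{W^2}\;\;\text{in}\;\;X\\
\partial_\mu f={}&0\;\;\text{on}\;\;\partial X\,,
\end{aligned}\right.
\end{equation}
where $W^2:=1+\rho^2|\nabla f|^2$ and $\mu$ is the outward normal. Where $\nabla f\neq0$, we set $\nu:=\nabla f/|\nabla f|$ and write the equation as $f_t=\cH[f]+\cE[f]$, with
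\[
\cH[f]:=\Delta f-f_{\nu\nu}=|\nabla f|\operatorname{div}\nu\;\;\text{and}\;\;\cE[f]:=\frac{f_{\nu\nu}+\rho^{-1}\langle\nabla\rho,\nabla f\rangle}{W^2}\,.
\]

The singularity at the axis is only apparent. If we replace the factor $\C$ by $\R^3$, then $f$ becomes a smooth function on $\hat X:=S^{n+2}$ or $B^4$, and the equation becomes
\[
f_t=\Delta_{\hat X}f-W^{-2}\left(\rho^2\nabla^2f(\nabla f,\nabla f)+\tfrac12|\nabla f|^2\langle\nabla(\rho^2),\nabla f\rangle\right).
\]
This has smooth coefficients, and is uniformly parabolic as long as $\nabla f$ is bounded. We apply the maximum principle and parabolic regularity theory \cite{Lieberman} in this form.

\begin{lem}[\emph{A priori} estimates]\label{lem:apriori}
Each smooth symmetric function which satisfies the boundary condition is the initial value of a symmetric solution to \eqref{eq:twist} on $X\times[0,\infty)$. For $t\ge t_1>0$, all derivatives of the solution are bounded in terms of $t_1$ and $\osc f(\cdot,0)$. As $t\to\infty$, the solution converges smoothly to a constant.
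\end{lem}
\begin{proof}
A symmetric solution exists for a short time, and its oscillation is nonincreasing. We bound the gradient by the two-point method of Andrews and Clutterbuck \cite{AC}. In the interior of $\Omega$, the equation reads
\[
f_t=(\Delta_\Omega f-f_{\nu\nu})+W^{-2}f_{\nu\nu}+\langle b(x,|\nabla f|),\nabla f\rangle\,,
\]
where $b$ is $\big((1+W^{-2})\cot r-(n-1)\tan r\big)\partial_r$ on the sphere and $(1+W^{-2})\rho^{-1}\partial_\rho$ on the ball. In either case, $\langle b(x,p)-b(x',p),x-x'\rangle\le0$.

Fix $L>\osc f(\cdot,0)$ and a time $t_1>0$ at which $f$ exists. Let $G:[0,d_1]\to[0,L]$ be the piece of a Grim Reaper which satisfies
\[
G(0)=0\,,\;\;G(d_1)=L\,,\;\;G'>0\,,\;\;G'(d_1)=1\;\;\text{and}\;\;\frac{G''}{1+(G')^2}=-\frac L{t_1}\,.
\]
For $x,x'\in\Omega$ with $|x-x'|\le d_1$, and $0\le t<t_1$, consider
\[
Z:=f(x,t)-f(x',t)-G(|x-x'|)-L(1-t/t_1)\,.
\]
It is negative when $t=0$, when $x=x'$, and when $|x-x'|=d_1$. Suppose that it first vanishes at $(x,x',t)$, and set $\nu:=(x-x')/|x-x'|$. Since $\Omega$ is convex and $f$ satisfies the Neumann condition on all of $\partial\Omega$, the first derivative test shows that $\nabla f=G'\nu$ at both points, and that either both points are interior, or $X=B^3$ and both lie in the interior of the axis. The second derivative test gives $f_{\nu\nu}(x)\le G''$, $-f_{\nu\nu}(x')\le G''$, and $f_{ee}(x)\le f_{ee}(x')$ for $e\perp\nu$. Since $\rho\le1$, and since on the axis of the ball the equation is $f_t=3f_{\rho\rho}+f_{yy}$, we obtain in both cases
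\[
0\le Z_t\le\frac{2G''}{1+(G')^2}+\frac L{t_1}<0\,,
\]
a contradiction. Letting $t\to t_1$, we conclude that $|\nabla f(\cdot,t_1)|\le G'(0)$.

Parabolic regularity theory now gives the higher derivative estimates and long-time existence. Any limit of time translates of $f$ towards $+\infty$ has constant spatial maximum, and so is constant by the strong maximum principle and the Hopf lemma. Since $\max f$ and $\min f$ are monotone, the last claim follows.
\end{proof}

\subsection{Barriers}

Our solutions will spiral around a minimal hypersurface $\Sigma$ which avoids the axis: the equator of $S^2$, the Clifford hypersurface $S^1\times S^{n-1}\subset S^{n+1}$, or the critical catenoid in $B^3$. We need two defining functions for it.

\begin{lem}\label{lem:defining}
There exist smooth symmetric functions $u$ and $h$ on $X$, and constants $\lambda,c_0>0$, with the following properties.
\begin{enumerate}
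\item[(i)] The critical set $Y$ of $u$ is nowhere dense, contains the axis, and is disjoint from $\Sigma:=\{u=0\}$.
\item[(ii)] $u\,\cH[u]\le-c_0u^2$ in $X\setminus Y$, and $u\,\partial_\mu u\ge0$ on $\partial X$.
\item[(iii)] $u\,(u_{\nu\nu}+\rho^{-1}\langle\nabla\rho,\nabla u\rangle)\le-c_0$ at the points of $X\setminus Y$ which are close to $Y$.
\item[(iv)] $h/u$ extends smoothly to $X$, with values in $(0,1]$. Moreover $|h|<1$, $\partial_\mu h=0$ on $\partial X$, and $\cH[h]=-\lambda h+O(h^2)$ near $\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
On $S^2$, take $u:=\cos r$ and $\lambda:=1$. On $S^{n+1}$ with $n\ge2$, take $u:=1-n\sin^2r$ and $\lambda:=2n$. In both cases,
\[
\cH[u]=(\cot r-(n-1)\tan r)u_r=-\lambda u\,,
\]
(i)--(iii) are immediate, and we may take $h$ to be a small multiple of $u$.

In the ball, the critical catenoid is $\{\rho=R(y)\}$, where $R(y):=\alpha\cosh(y/\alpha)$, and $\alpha>0$ is such that $yR'=R$ on its boundary circles $\{y=\pm y_0\}$. Set $\sigma:=\rho/R(y)$ and $u:=1-\sigma^2$. Then $Y$ is the axis, and the expression in (iii) tends to $-4/R^2$ there. Using $RR''=1+(R')^2$, we compute
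\[
\cH[u]=-\frac{2u}{R^2(1+\sigma^2(R')^2)}\;\;\text{and}\;\;\partial_\mu u=2\sigma^2\left(\frac{yR'}R-1\right).
\]
On $\partial B^3$, both $u$ and $yR'/R-1$ have the sign of $|y|-y_0$. So (i)--(iii) hold.

Let $\varphi>0$ be the first eigenfunction of the Jacobi operator of $\Sigma$:
\[
\Delta_\Sigma\varphi+|A|^2\varphi=\lambda\varphi\;\;\text{in}\;\;\Sigma\,,\qquad\partial_\mu\varphi=\varphi\;\;\text{on}\;\;\partial\Sigma\,.
\]
It is rotationally symmetric, and testing the Rayleigh quotient with a constant shows that $\lambda>0$. Choose a symmetric function $h$ near $\Sigma$ with $h=0$ and $\nabla h=\nu/\varphi$ on $\Sigma$, where $\nu=\nabla u/|\nabla u|$. Its level sets form a variation of $\Sigma$ with normal speed $\varphi$, so their mean curvature is $-\lambda\varphi h+O(h^2)$. Hence $\cH[h]=-\lambda h+O(h^2)$.

The function $\partial_\mu h=\langle x,\nabla h\rangle$ on $\partial B^3$ vanishes along $\partial\Sigma$, as does its $\nu$-derivative, which is $\varphi^{-1}+\partial_\mu(\varphi^{-1})$. So $\partial_\mu h=h^2q$ on $\partial B^3$ for some smooth symmetric $q$. Replacing $h$ by $h+\frac12(1-|x|^2)h^2q$, we achieve $\partial_\mu h=0$ without changing $\nabla h$ on $\Sigma$. Finally, compose $h$ with a smooth nondecreasing function which is the identity near zero and locally constant outside a small interval, extend by constants, and multiply by a small positive number.
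\end{proof}

Set $U(x,t):=\e^{-\lambda t}h(x)$. By a \emph{supersolution} to \eqref{eq:twist}, we mean a function which is locally the minimum of at most two smooth supersolutions (with $\partial_\mu\ge0$ on $\partial X$). Subsolutions are defined analogously. The comparison principle applies to such functions.

\begin{prop}\label{prop:barriers}
There exist $t_0<0$, $\eps\in(0,\lambda)$, a supersolution $f^+$ and a subsolution $f^-$ to \eqref{eq:twist} on $X\times(-\infty,t_0]$, both symmetric, such that $f^-<U<f^+$ and
\begin{enumerate}
\item[(a)] for each $L>0$, $f^\pm-U\to0$ uniformly on $\{|U|\le L\}$ as $t\to-\infty$;
\item[(b)] if $\pm h(x)>0$, $\eta\in(0,1]$ and $t+\eta\le t_0$, then
\[
|f^\pm(x,t+\eta)|\le\e^{-\eps\eta}|f^\pm(x,t)|+1\,.
\]
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to construct $f^+$: the pair $(-u,-h)$ also satisfies (i)--(iv), and we take $f^-$ to be the negative of the corresponding supersolution. Fix $\beta>0$ with $2\beta<\min\{\lambda,c_0\}$, and set $\eps:=\lambda-\beta>\beta$. Throughout, $t$ is assumed to be sufficiently negative.

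We claim that, for small $\delta>0$ and large $C_1$,
\[
F_1:=\e^{-\eps t}(\e^s-1)+C_1\e^{\eps t}\,,\;\;\text{where}\;\;s:=\e^{-\beta t}h\,,
\]
is a supersolution on $\{h\le\delta\}$. It certainly satisfies the boundary condition. On $\{|h|\le\delta\}$, (iv) gives
\[
\partial_tF_1-\cH[F_1]=\e^{-\eps t}\big(\eps Q(s)+O(|hs|\e^s)\big)+\eps C_1\e^{\eps t}\,,\;\;\text{where}\;\;Q(s):=1+(s-1)\e^s\,.
\]
Now $Q(s)\ge C^{-1}\frac{s^2}{1+|s|}\e^s$, while $|hs|=(\e^{\beta t}+|h|)\frac{s^2}{1+|s|}$. So, if $\delta$ is small,
\[
\partial_tF_1-\cH[F_1]\ge\tfrac\eps2\e^{-\eps t}Q(s)+\eps C_1\e^{\eps t}\,.
\]
On the same set, $\rho$ and $|\nabla h|$ are bounded below and $\nabla F_1=p\nabla h$, where $p:=\e^{s-\lambda t}$. Hence
\[
|\cE[F_1]|\le C\e^{-\beta t}\frac p{1+p^2}\,.
\]
If $s\ge-1$, this is at most $C\e^{\eps t}$, which is absorbed by taking $C_1$ large. If $s\le-1$, it is at most $C\e^{-\beta t}\le\frac\eps2\e^{-\eps t}Q(-1)\le\frac\eps2\e^{-\eps t}Q(s)$. On $\{h\le-\delta\}$, the first and second spatial derivatives of $F_1$ on $\hat X$ tend to zero uniformly as $t\to-\infty$, while $\partial_tF_1\to+\infty$. This proves the claim.

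Next fix $m\ge2(\lambda+1)/c_0$, and consider
\[
F_2:=\e^{-\lambda t}(\e^{-\beta t}u)^m\;\;\text{on}\;\;\{u\ge\e^{\beta t}\}\,.
\]
By (ii), $\partial_\mu F_2\ge0$ on $\partial X$ and, away from $Y$,
\[
\partial_tF_2-\cH[F_2]\ge(mc_0-m\beta-\lambda)F_2\ge F_2\ge\e^{-\lambda t}\,.
\]
Moreover,
\[
W^2\cE[F_2]=\frac{mF_2}{u^2}\Big(u\big(u_{\nu\nu}+\rho^{-1}\langle\nabla\rho,\nabla u\rangle\big)+(m-1)|\nabla u|^2\Big)\,.
\]
By (iii), this is negative in a fixed neighbourhood of $Y$. Outside that neighbourhood, $W^2\ge C^{-1}F_2^2/u^2$, so $|\cE[F_2]|\le C/F_2\le F_2$. Thus $F_2$ is a supersolution away from $Y$, and hence also on $Y$ by continuity.

Where $\e^{\beta t}\le u\le\e^{\beta(t+1)}$, we have $0<s\le\e^\beta$, and so
\begin{equation}\label{eq:gluing}
F_1\le C\e^{-\eps t}<\e^{-\lambda t}\le F_2\,.
\end{equation}
Where $h=\delta$, we have $F_2<F_1$, since $F_1$ grows doubly exponentially there as $t\to-\infty$. So
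\[
f^+:=\begin{cases}F_1&\text{where }u\le\e^{\beta t},\\ \min\{F_1,F_2\}&\text{where }u\ge\e^{\beta t}\text{ and }h\le\delta,\\ F_2&\text{where }h\ge\delta\end{cases}
\]
is a supersolution. Since $\e^s-1\ge s$ and $h<1$, we have $f^+>U$. On $\{|U|\le L\}$, we eventually have $f^+=F_1$, and (a) follows because $s=\e^{\eps t}U$. Finally, $F_1$ and $F_2$ each satisfy the inequality in (b). This implies (b) for $f^+$: by \eqref{eq:gluing}, if $f^+(x,t)=F_2(x,t)$, then $F_2$ is still defined at $(x,t+\eta)$.
\end{proof}

\subsection{The eternal solution and its asymptotics}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
For each large $j$, choose a smooth symmetric function $f^j(\cdot,-j)$ which satisfies the boundary condition, lies between $f^-(\cdot,-j)$ and $f^+(\cdot,-j)$, and satisfies
\begin{equation}\label{eq:initial}
|f^j-f^\pm|\le1\;\;\text{on}\;\;\{\pm U\ge1\}\;\;\text{at time}\;\;{-j}\,.
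\end{equation}
This is possible since $f^-<f^+$, and smooth symmetric functions which satisfy the boundary condition are uniformly dense among continuous symmetric functions. Let $f^j$ be the resulting solution. Then $f^-\le f^j\le f^+$ for $t\le t_0$. By Lemma \ref{lem:apriori}, a subsequence converges locally smoothly to a solution $f$ on $X\times\R$, which tends smoothly to a constant as $t\to+\infty$. So $M_t:=M[f(\cdot,t)]$ is an embedded eternal solution with the required forward limit.

To see that it fills $X$, fix $\eta\in(0,1]$ and $L\ge1$. Consider
\[
v(x,t):=f^j(x,t)-f^j(x,t+\eta)\;\;\text{on}\;\;\{U\ge L\,,\;-j\le t\le t_L\}\,,
\]
where $t_L\le t_0-1$ is chosen, using Proposition \ref{prop:barriers}(a), so that $|f^\pm-U|\le1$ on $\{|U|\le L\}$ for $t\le t_L+1$. We claim that
\[
v\ge(1-\e^{-\eps\eta})L-2\,.
\]
This holds at $t=-j$ by \eqref{eq:initial} and Proposition \ref{prop:barriers}(b). It holds on $\{U=L\}$ since $v\ge(1-\e^{-\lambda\eta})L-2$ there. As a difference of two solutions, $v$ satisfies a linear parabolic equation with no zeroth order term, together with the Neumann condition. So the claim follows from the maximum principle and the Hopf lemma. The same estimate holds for $-v$ on $\{U\le-L\}$. Letting $j\to\infty$, and recalling that $L$ is arbitrary, we conclude that
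\[
|f(x,t)-f(x,t+\eta)|\to\infty\;\;\text{as}\;\;t\to-\infty\;\;\text{for every}\;\;x\notin\Sigma\,.
\]

Now let $x$ be an interior point of $X$ which lies neither on $\Sigma$ nor on the axis. We have shown that the number of times that the graph $\{\theta=f\}$ passes through $x$ during $[t,t+\eta]$ tends to infinity as $t\to-\infty$. On the other hand, if the graph misses a small ball $B_r(x)$ at time $t$, then comparison with a shrinking sphere shows that it misses $x$ during $[t,t+\eta]$, for some $\eta=\eta(r)>0$. So the distance from $x$ to the graph tends to zero as $t\to-\infty$. Since such points $x$ are dense, the graphs fill $X$, and so do their odd doublings $M_t$. In the ball, the graphs are the half-discs in the statement of the theorem.

Finally, the area formula, the Cauchy--Schwarz inequality and the first variation of area yield
\[
\int_X\#\{t'\in[t,t+1]:x\in M_{t'}\}\,dx=\int_t^{t+1}\!\!\int_{M_{t'}}|H|\le\area(M_t)\,.
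\]
By Fatou's lemma, the left hand side tends to infinity as $t\to-\infty$.
\end{proof}

\end{document}
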